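\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\rR}{\mathcal{R}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\WW}{\mathsf{W}}
\newcommand{\eu}{\mathsf{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bt}{\boldsymbol{\tau}}
\newcommand{\wZ}{\widehat{Z}}
\newcommand{\wS}{\widehat{S}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\RHom}{\operatorname{RHom}}
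\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Ab}{\operatorname{Ab}}
\newcommand{\ad}{\operatorname{ad}}

\title[S-duality with descendent insertions]{S-duality with descendent insertions on the projective plane and rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove S-duality, in every rank, for the tautological intersection theory of moduli spaces of sheaves on a rational surface whose canonical class has negative degree. The Vafa--Witten series with Donaldson's observables inserted is mock modular in a coupling constant which takes values in the cohomology ring of the surface. The series with an arbitrary descendent insertion converges, and is a combination of mock modular forms whose coefficients come from Hilbert schemes of points. We also show that the rank $r$ Donaldson--Thomas invariants of the Calabi--Yau 4-fold $\oO_{\PP^2}(-1)\oplus\oO_{\PP^2}(-2)$ form a mock modular form of weight $r^2-3/2$.
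\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
Let $M$ be the moduli space of stable sheaves on $\PP^2$ with rank $r$, first Chern class $l$ prime to $r$, and discriminant $\Delta=l^2-2r\ch_2$. Up to sign, its Euler number is a Donaldson--Thomas (DT) invariant of the local projective plane. The S-duality conjecture of Vafa and Witten~\cite{VW} predicts a modular transformation law for the generating series of these numbers. In rank two they are given by class numbers~\cite{Kly}. Toda~\cite{Toda} expressed the series of any rank through modular forms and indefinite theta series, deduced its convergence, and raised the problem of its modular completion. Completions have since been constructed by Manschot~\cite{Man} in rank three, and for general rank in the physics literature~\cite{AMP}, \cite{Al}, \cite{CM}.

These works concern the integral $\int_Mc(T_M)$ and its refinement by Betti numbers. But S-duality should hold for all the correlation functions of the gauge theory, that is, for the integrals
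\begin{align}\label{intro:int}
\int_M c(T_M)\cdot f,
\end{align}
where $f$ is a \emph{descendent}: a polynomial in the K\"unneth components of the Chern character of the universal sheaf. Taking $f$ of top degree, one sees that the numbers (\ref{intro:int}) contain all tautological intersection numbers of $M$, among them the Donaldson invariants of rank $r$. They are not motivic, and motivic Hall algebras do not compute them.

In rank one, their generating series are the subject of a conjecture of Okounkov~\cite{Ok}. In rank two, S-duality with Donaldson's observables was derived by physical arguments by Labastida--Lozano~\cite{LL} and Manschot--Moore~\cite{MM}. In this paper we prove it for every rank and every descendent.

\subsection{Main result}
Let $S$ be a smooth projective rational surface, with canonical class $K$, topological Euler number $\chi(S)$ and $\Lambda=H^2(S,\ZZ)$. Let $J$ be an ample class with $K\cdot J<0$. We allow the coupling constant to be a cohomology class
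\begin{align*}
\bt=\tau+t,\qquad \tau\in\hH,\quad t\in H^2(S,\CC)\oplus H^4(S,\CC),
\end{align*}
where $\hH$ is the upper half plane. Put $\mathfrak d=\ch_1^2/2r-\ch_2$. For $r\ge1$ and $\beta\in\Lambda/r\Lambda$ we consider
\begin{align}\label{intro:Z}
Z_{r,\beta}(\bt)=\sum_{\Delta}\int_{M}c(T_M)\exp\left(2\pi i\int_S\bt\cdot\Big(\mathfrak d(\mathcal E)-\frac{r}{24}c(T_S)\Big)\right).
\end{align}
Here $M$ is the moduli space of $J$-slope stable sheaves with invariants $(r,\beta,\Delta)$, and $\mathcal E$ is a (twisted) universal sheaf. If there are strictly semistable sheaves, the integral is defined using Joyce's classes (Definition~\ref{def:M}). We regard (\ref{intro:Z}) as a formal power series in $t$. For $S=\PP^2$ and $t=0$ it is the series of~\cite{Toda}, up to normalization (Remark~\ref{rmk:DT}).

The \emph{completion} $\wZ_{r,\beta}$ is obtained by adding explicit terms, built from series of lower rank and from error functions in at most $r-1$ variables (Definition~\ref{def:Z}). We write $\wZ_r=(\wZ_{r,\beta})_\beta$.

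Let $\gamma$ be an element of the metaplectic cover of $\mathrm{SL}_2(\ZZ)$, with automorphy factor $j(\tau)=c\tau+d$. We compute $\gamma\bt$ and $\log j(\bt)$ in the ring $H^*(S,\CC)$. Let $\upsilon$ be the multiplier of the Dedekind function $\eta$, and $\rho_r$ the Weil representation of the even lattice $\Lambda(-1)\otimes A_{r-1}$.

\begin{thm}\label{thm:A}
For every $r\ge1$, the Taylor coefficients of $Z_{r,\beta}(\bt)$ and $\wZ_{r,\beta}(\bt)$ in $t$ converge on $\hH$, and
\begin{align*}
\wZ_r(\gamma\bt)=\upsilon(\gamma)^{-r\chi(S)}\exp\left(-\frac12\int_S\big(c_2(S)+r^2(1-K)\big)\log j(\bt)\right)\rho_r(\gamma)\wZ_r(\bt).
\end{align*}
\end{thm}

Thus the weight is itself a cohomology class. For $\PP^2$, with hyperplane class $H$, we obtain
\begin{align*}
\wZ_{r,l}\Big(\frac{-1}{\bt}\Big)=\frac{(-1)^{r-1}}{\sqrt r}\,e^{-\frac12\int_{\PP^2}(r^2+3r^2H+3H^2)\log(\bt/i)}\sum_{l'\bmod r}e^{-2\pi i ll'/r}\wZ_{r,l'}(\bt).
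\end{align*}

Now let $f$ be any descendent which is invariant under twisting (Subsection~\ref{subsec:desc}). We give weight $k$ to the components of $\ch_k$, put $q=e^{2\pi i\tau}$, and set
\begin{align*}
Z_{r,\beta}(f)=\sum_\Delta q^{\frac{\Delta}{2r}-\frac{r\chi(S)}{24}}\int_Mc(T_M)\cdot f.
\end{align*}
Let $\rR$ be the algebra generated by the Eisenstein series $E_2$ and the series
\begin{align*}
\prod_{n\ge1}(1-q^n)^{\chi(S)}\sum_{n\ge0}q^n\int_{S^{[n]}}c(T_{S^{[n]}})\cdot g,
\end{align*}
where $g$ is a descendent of the universal ideal sheaf. These are the series of Okounkov's conjecture; see Mozgovoy~\cite{Moz2} for their description as multiple $q$-zeta values.

\begin{thm}\label{thm:B}
If $f$ has weight at most $w$, then $Z_r(f)$ converges on $\hH$ and is a finite sum
\begin{align*}
Z_r(f)=\sum_ih_i\cdot Z_r(g_i),\qquad h_i\in\rR.
\end{align*}
Here each $g_i$ is a descendent with coefficients in $\rR$, and $\wZ_r(g_i)$ is modular of weight $w_i-\chi(S)/2$ for $\upsilon^{-r\chi(S)}\rho_r$, for an integer $w_i\le w$. The $h_i$ and $g_i$ do not depend on $J$.
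\end{thm}

The same proof applies to a Calabi--Yau 4-fold. Let $X$ be the total space of $\oO_{\PP^2}(-1)\oplus\oO_{\PP^2}(-2)$, with $\CC^*$ acting on the fibers with weights $(1,-1)$. Compactly supported stable two dimensional sheaves on $X$ are sheaves on the zero section. Their obstruction space is the sum of $\Ext^1(E,E(-1))$ and its dual. So for $l$ prime to $r$, the equivariant DT invariant~\cite{OT} of $X$, for a suitable orientation and with the equivariant parameter set to $1$, is
\begin{align*}
\mathrm{DT}_4(r,l,\Delta)=(-1)^{(r-1)l}\int_Mc\big(\Ext^1(\mathcal E,\mathcal E(-1))\big).
\end{align*}
For the other $l$ we integrate over Joyce's class.

\begin{thm}\label{thm:C}
For every $r\ge1$, the vector of series
\begin{align*}
\sum_\Delta \mathrm{DT}_4(r,l,\Delta)\,q^{\frac{\Delta}{2r}-\frac r{24}},\qquad l\in\ZZ/r\ZZ,
\end{align*}
converges on $\hH$. Its completion is modular of weight $r^2-3/2$ for $\upsilon^{-r}\rho_r$.
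\end{thm}

\subsection{Strategy of the proof}
Yoshioka's method~\cite{Yo}, followed in~\cite{Toda}, combines a blow-up formula, a wall-crossing formula, and the emptiness of some moduli spaces on a ruled surface. With insertions, the first two mix all the descendents, and neither is visibly modular. We proceed in four steps.
\begin{itemize}
\item We absorb $c(T_M)$ into Joyce's wall-crossing formula~\cite{Joy}. The Lie bracket then becomes a residue at infinity, and each descendent interacts with only finitely many others. Residues of this kind were used in $K$-theory by Liu~\cite{Liu}.
\item We extend the blow-up formula of Nakajima--Yoshioka~\cite{NY} and Kuhn--Tanaka~\cite{KT} to strictly semistable sheaves, and solve it by a matrix version of the Jacobi triple product.
\item We construct an action of the modular group on descendents which is compatible with both formulas. As in~\cite{GNY}, the structure constants come from a Nekrasov partition function. The transformation law we need for it was predicted in~\cite{MNW}, \cite{BFFLM}. We deduce it from a theorem of Kuhn--Leigh--Tanaka~\cite{KLT}; the link between blow-up equations and modularity was observed in~\cite{HSW}.
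\item By induction on the rank, the failure of modularity does not depend on the polarization. Comparing the two sides of the Cremona transformation then shows that it vanishes. No closed formula and no empty chamber is needed.
\end{itemize}
Our completion is a Gaussian average of the wall-crossing formula. It follows the construction of generalized error functions in~\cite{ABMP} and the proposal of~\cite{AMP} for the case without insertions.

\section{Preliminary}
We work over $\CC$. Throughout, $S$ is a smooth projective rational surface, $\HH=H^*(S,\CC)$ and $y=\operatorname{Im}\tau$. For a Chern character $\alpha=(r,\beta,\ch_2)$ with $r>0$ we put $\Delta(\alpha)=\beta^2-2r\ch_2$ and $\mu^J(\alpha)=J\cdot\beta/r$.

\subsection{Descendents and masses}\label{subsec:desc}
A \emph{formal class} $E$ consists of a rank $\ch_0=r$ and a sequence $\ch_1,\ch_2,\ldots$ of arbitrary elements of $\HH$. Sums, duals and products are defined by the usual rules for Chern characters. An element $\varphi\in\HH$, for instance a scalar, defines the formal class $e^\varphi$ with $\ch_k=\varphi^k/k!$.

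Let $D=D(S)$ be the algebra of polynomial functions of $(\ch_k)_{k\ge1}$. The coordinates of $\ch_k$ have \emph{weight} $k$, and the subspace $D_{\le w}$ of weight at most $w$ is finite dimensional. A perfect complex on $B\times S$ is a formal class with coefficients in $H^*(B)$. So a homology class on $B$ defines a linear functional on $D$. For $r>0$ we have
\begin{align*}
D=D^\circ\otimes\CC[\ch_1/r],
\end{align*}
where $D^\circ$ consists of the $f$ with $f(Ee^\varphi)=f(E)$ for all $\varphi\in\HH$. We call $\ch_1/r\in\HH$ the \emph{center}, and identify $D^\circ$ with the functions of $(\ch_k)_{k\ge2}$ by setting the center to zero.

A \emph{mass} is a pair $(L,m)$ of a line bundle and a sign $m=\pm1$. We put
\begin{align*}
u=(m+L)(m+L-K)\in\HH,\qquad \ell=\frac12\int_Su,\qquad b=\chi(S)+2\ell.
\end{align*}
Note that $u$ is invertible. We consider two cases:
\begin{itemize}
\item[(I)] $L=\oO_S$ and $m=1$;
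\item[(II)] $S$ is $\PP^2$ or an iterated blow-up of it, and $L$ is the pull-back of $\oO(-1)$.
\end{itemize}
A nef class $J\in\Lambda_\RR$ with $J^2>0$ is \emph{admissible} if $(K-L)\cdot J<0$. Admissible classes form a convex cone. They satisfy $K\cdot J<0$ and $L\cdot J\le0$.

\subsection{Lie algebras}
For a $K$-theory class $V$ put $\eu(Ve^z)=\sum_ic_i(V)z^{\operatorname{rk}V-i}$. We write $\Res_z$ for the coefficient of $z^{-1}$ in the expansion at $z=\infty$. Given a symmetric, bimultiplicative kernel $N(E,F)$ which is invariant under simultaneous twists, one defines a bracket of functionals by
\begin{align}\label{bracket}
[v,v'](f)=\Res_z\,(v\otimes v')\big(f(Ee^z\oplus F)\,N(Ee^z,F)\big).
\end{align}
It is a Lie bracket modulo the image of the infinitesimal twist by $e^z$ (cf.~\cite[Chapter~4]{Joy}). In positive rank we represent elements of the quotient by functionals for which the $H^0$-component of $\ch_1$ is zero. We use three instances, each graded by Chern characters.

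\smallskip
(1) The Lie algebra $\fg_0$ is Joyce's. Its functionals come from homology classes of families of perfect complexes, and its kernel is
\begin{align*}
N_0(E,F)=\eu(\RHom(E,F))\,\eu(\RHom(F,E)).
\end{align*}

(2) The Lie algebra $\widetilde\fg$ is defined in the same way from families of finite sequences $(E_s)_{s\in\ZZ}$ of complexes, using the descendents of all the $E_s$ and the kernel
\begin{align*}
\prod_s\frac{N_0(E_s,F_s)}{\eu(\RHom(E_s,F_{s-1}\otimes L))\,\eu(\RHom(F_s,E_{s-1}\otimes L))}.
\end{align*}
It contains a copy $v\mapsto v^{(s)}$ of $\fg_0$ for each $s$, and non-adjacent copies commute. If $v,v'$ come from families $E,F$, then
\begin{align}\label{commute}
[v^{(s)},v'^{(s-1)}]=0\quad\text{if }\RHom(E,F\otimes L)[1]\text{ is a vector bundle},
\end{align}
since the kernel is then a polynomial in $z$.

\smallskip
(3) The Lie algebra $\fg$ is formed from all functionals on $D$. Write $\operatorname{td}(S)(1-e^{m+L})=\sum_n\mathsf g_n$, graded by complex degree with $\deg m=1$. For formal classes of ranks $r,r'$ the kernel is
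\begin{align}\label{N}
N(Ee^z,F)=(-z^2)^{-\ell rr'}\exp\Big(2\sum_{n,k}\log^{(n+k-2)}(z)\int_S\mathsf g_n\ch_k(E\otimes F^\vee)\Big).
\end{align}
The sum is over even $n\ge2$ and $k\ge0$ with $(n,k)\ne(2,0)$, and $\log^{(i)}$ is the $i$-th derivative of $\log$. We have $\mathsf g_2=-u/2$. The term $(n,k)$ has degree $2-n$ if we add the weight to the degree in $z$. In particular the residue (\ref{bracket}) involves only finitely many terms.

For functionals $v_i$ and $\varphi_i\in\HH$ with $H^0$-components $a_i$, put
\begin{align}\label{product}
\langle v_1e^{\varphi_1}\cdots v_ne^{\varphi_n}\rangle(f)=\Big(\bigotimes_iv_i\Big)\Big(f\big(\textstyle\bigoplus_iE_ie^{\varphi_i}\big)\displaystyle\prod_{i<i'}N(E_ie^{\varphi_i},E_{i'}e^{\varphi_{i'}})\Big).
\end{align}
This is a series of homogeneous rational functions of $(\varphi_i)$, of degrees tending to $-\infty$, with poles only on the hyperplanes $a_i=a_{i'}$. Add a factor $ve^z$ and apply the residue theorem in each degree. This shows that $[v,-]$ acts on (\ref{product}) as a derivation, and gives the Jacobi identity for $\fg$.

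\smallskip
Put $\epsilon(\alpha)=(-1)^{(r-1)L\cdot\beta}$. For complexes of classes $\alpha,\alpha'$, the Grothendieck--Riemann--Roch theorem gives
\begin{align*}
N(E,F)=\frac{\epsilon(\alpha+\alpha')}{\epsilon(\alpha)\epsilon(\alpha')}\cdot\frac{N_0(E,F)}{\eu(\RHom(E,F\otimes L)e^m)\,\eu(\RHom(F,E\otimes L)e^m)},
\end{align*}
because the terms with odd $n$ cancel between the two orders. For $v\in\widetilde\fg$ of total class $\alpha$, put $E=\bigoplus_sE_se^{sm}$ and
\begin{align*}
\pi(v)(f)=\epsilon(\alpha)\,v\left(f(E)\,\frac{\eu'(\RHom(E,E))}{\eu'(\RHom(E,E\otimes L)e^m)}\right).
\end{align*}
The prime means that the summands twisted by $e^0$ are omitted. For two such functionals, the integrand of (\ref{bracket}) is rational in $z$ with poles in $\ZZ$. Its residue at $z=sm$ is $\pi[\mathrm{sh}^sv,v']$, where $\mathrm{sh}$ is the shift of sequences. Hence $\sum_s\mathrm{sh}^sv\mapsto\pi(v)$ is a Lie algebra homomorphism from shift invariant sums to $\fg$. We denote it also by $\pi$.

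\subsection{Wall-crossing coefficients}
Take letters $x_1,\ldots,x_n$ with ranks $r_i>0$, and work in the free associative algebra modulo words with a repeated letter. For $\nu\in\RR^n$ and $I\subset\{1,\ldots,n\}$, let $\nu_I$ be the average of the $\nu_i$, $i\in I$, weighted by rank. Let $\overline\nu$ be the average over all $i$. We write $\prod^\downarrow$ and $\prod^\uparrow$ for products whose index decreases, respectively increases, from left to right. For $\mu,\nu\in\RR^n$ there is a unique factorization
\begin{align*}
\prod^\downarrow_{\lambda\in\RR}\exp\Big(\sum_{\mu_i=\lambda}x_i\Big)=\prod^\downarrow_{\lambda\in\RR}\exp\Big(\sum_{\nu_I=\lambda}\WW_I\Big),
\end{align*}
where $\WW_I$ is a Lie polynomial, multilinear in the letters of $I$. Put $\WW(\mu,\nu)=\WW_{\{1,\ldots,n\}}$. Its coefficients are Joyce's numbers $U$, recalled in~\cite[Subsection~2.6]{Toda}. It has the following properties.
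\begin{itemize}
\item[(W1)] For any $\mu'$, the polynomial $\WW(\mu,\nu)$ is the sum, over partitions of $\{1,\ldots,n\}$ into blocks $I$, of $\WW((\mu'_I),(\nu_I))$ evaluated on the elements $\WW(\mu|_I,\mu'|_I)$.
\item[(W2)] $\WW(\mu,\nu)$ is locally constant in $\nu$ off the hyperplanes $\nu_I=\nu_{I'}$, where $I'$ is the complement of $I$. It jumps by $[\WW_I,\WW_{I'}]$ when $\nu_I-\nu_{I'}$ becomes negative at a general point.
\item[(W3)] If $\WW(\mu,\nu)\ne0$, then $\sum_ir_i\mu_i(\nu_i-\overline\nu)\le0$.
\end{itemize}
The first two follow from uniqueness. For the third, summation by parts gives $\sum_i(\mu_i-\mu_{i+1})\sum_{k\le i}r_k(\nu_k-\overline\nu)$. Every term is non-positive if Joyce's number $S$ is non-zero. A non-zero term of $U$ is a concatenation of such sequences with the same $\overline\nu$, after merging letters of equal $\mu$.

Let $\widehat\WW(\mu,\nu)$ be the average of $\WW(\mu,\nu+\delta)$ for the probability measure proportional to $e^{-2\pi y\sum r_i\delta_i^2}d\delta$. It is smooth in $\nu$. For $\vec\beta\in\Lambda^n$ and $r=\sum r_i$, put
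\begin{align*}
\mu^J=(J\cdot\beta_i/r_i)_i,\qquad Q(\vec\beta)=\frac{(\sum\beta_i)^2}{2r}-\sum\frac{\beta_i^2}{2r_i}.
\end{align*}
Then $\Delta(\sum\alpha_i)/2r=Q(\vec\beta)+\sum\Delta(\alpha_i)/2r_i$. Fix a norm $|\vec\beta|$ on tuples modulo those of the form $(r_i\lambda)_i$.

\begin{lem}\label{lem:bound}
Let $J_0,J$ be nef classes of square $1$. There is $C>0$ such that $Q(\vec\beta)\ge C|\vec\beta|^2$ whenever $\WW(\mu^{J_0},\mu^J)\ne0$. Any derivative of $\widehat\WW$ in $\nu$ at $(\mu^{J_0},\mu^J)$, multiplied by $q^{Q(\vec\beta)}$, is $O(e^{-Cy|\vec\beta|^2})$. The bounds are locally uniform in $J_0$, $J$ and $\tau$.
\end{lem}
\begin{proof}
Let $\varrho$ be the distance from $\mu^J$ to the half space of (W3), in the norm $\sum r_i\nu_i^2$. The derivatives of $\widehat\WW$ are bounded by a polynomial in $\varrho$ times $e^{-2\pi y\varrho^2}$. So it suffices to show $Q+\varrho^2\ge C|\vec\beta|^2$.

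Regard $(\beta_i/r_i)$ as an element of $\Lambda_\RR\otimes(\RR^n/\RR)$. Decompose the second factor into the line through $\mu^{J_0}$ and its orthogonal complement. The component in the complement is orthogonal to $J_0$, so $Q$ is positive definite on it. The component in the line is a class $\xi$ with $J_0\cdot\xi\ge0$, and it contributes $-\xi^2/2+\max(J\cdot\xi,0)^2$. This is positive for $\xi\ne0$ by the Hodge index theorem. Indeed, $-\xi^2/2+(J\cdot\xi)^2$ is positive definite, and if $J\cdot\xi<0$ then $\xi$ is orthogonal to a class between $J_0$ and $J$.
\end{proof}

\subsection{Joyce's classes}
For ample $J$ and $\alpha$ of positive rank, Joyce~\cite[Chapters 5 and 7]{Joy} defines an element $M^J_\alpha\in\fg_0$. It comes from families of slope semistable sheaves, is compatible with tensoring by line bundles, and is the virtual class of the moduli space if there are no strictly semistable sheaves. It satisfies the wall-crossing formula
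\begin{align}\label{WCF}
M^J_\alpha=\sum_{n\ge1}\frac1{n!}\sum_{\alpha_1+\cdots+\alpha_n=\alpha}\WW(\mu^{J_0},\mu^J)(M^{J_0}_{\alpha_1},\ldots,M^{J_0}_{\alpha_n}).
\end{align}
We use (\ref{WCF}) to define $M_\alpha^J$ for all admissible $J$. By Lemma~\ref{lem:bound} and the Bogomolov inequality, the sum is finite and vanishes if $\Delta(\alpha)<0$. By (W1), the formula then holds for all admissible $J_0,J$. Let $M^J_\lambda$ be the formal sum of the $M^J_\alpha$ of slope $\lambda$.

We also use pairs. Inserting $\eu(R\Gamma(E)e^z)^{-1}$ in (\ref{bracket}) defines an action $v\cdot v'$ of $\fg_0$ on functionals. Let $\mathbf 1$ be evaluation at the zero complex, and put
\begin{align*}
P=\mathbf 1+\sum_{\operatorname{rk}\alpha=1,\ \mu^J(\alpha)\ge0}M_\alpha\cdot\mathbf 1.
\end{align*}

\begin{lem}\label{lem:pair}
Let $J$ be admissible and $\lambda_0>0$. All components of slope greater than $\lambda_0$ of the following element vanish:
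\begin{align}\label{pair}
\Big(\prod^\downarrow_{\lambda>\lambda_0}\exp M^J_\lambda\Big)^{-1}\cdot P.
\end{align}
\end{lem}
\begin{proof}
First let $J$ be ample. Semistable sheaves of non-negative slope have $H^2=0$, because $K\cdot J<0$. So $P-\mathbf 1$ is the sum of the virtual classes of the spaces of non-zero pairs $\oO_S\to E$ of rank one, which are virtual projective bundles over Hilbert schemes.

We use two formulas of Joyce~\cite[Chapters 5 and 8]{Joy}; see also~\cite[Section~5]{BLM}. By the wall-crossing formula for Bradlow pairs, the $\alpha$-component of (\ref{pair}) for $\lambda_0=\mu^J(\alpha)$ is the virtual class of the space of Joyce--Song pairs of class $\alpha$. By the formula which defines $M_\alpha$, this class is the $\alpha$-component of $\exp(M_{\lambda_0})\cdot\mathbf 1$. The second formula is stated for $\alpha(A)$, with $A$ a sufficiently ample curve. It implies the formula for $\alpha$. Indeed, the pair space for $\alpha$ is the virtual zero locus of the tautological section of the bundle $H^0(E(A)|_A)$ on the pair space for $\alpha(A)$. The Euler class of this bundle is multiplicative in $E$, and turns $\eu(R\Gamma(E(A)))^{-1}$ into $\eu(R\Gamma(E))^{-1}$.

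Hence the $\alpha$-component of (\ref{pair}) vanishes for $\lambda_0$ just below $\mu^J(\alpha)$. When $\lambda_0$ decreases through a smaller value $\lambda$, the element (\ref{pair}) is multiplied by $\exp(-M_\lambda)$. The change in the $\alpha$-component involves only components of smaller rank and of slope greater than $\lambda$. These vanish by induction on the rank.

For general $J$, fix $\alpha$ and a general $\lambda_0$, and approximate $J$ by ample classes. Only finitely many decompositions of $\alpha$ occur, since their slopes are bounded. The rank one classes which have slope zero for $J$ and negative slope for the approximation do not matter: they have $H^0=H^2=0$, so $M_\alpha\cdot\mathbf 1=0$.
\end{proof}

\subsection{Generating series}\label{subsec:series}
\begin{defi}\label{def:M}
We define $\MM^J_\alpha\in\fg$ by
\begin{align*}
\sum_{\mu^J(\alpha)=\lambda}\MM^J_\alpha=\pi\Big(\log\prod^\uparrow_{s\in\ZZ}\exp (M_\lambda^{J})^{(s)}\Big).
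\end{align*}
\end{defi}
Thus $\MM_\alpha^J$ is $M_\alpha^J$ capped with $\epsilon(\alpha)\eu(-\RHom(E,E\otimes L)e^m)$, plus finitely many corrections from decompositions of $\alpha$ into classes of equal slope. In case (I), if $J$ is ample and there are no strictly semistable sheaves, then $\MM^J_\alpha(f)$ is the integral (\ref{intro:int}).

In case (II) the corrections vanish by (\ref{commute}). Moreover Serre duality shows that $N$ and $\MM^J_\alpha$ are then unchanged under
\begin{align}\label{dual}
(L,m)\mapsto(K-L,-m).
\end{align}
Here the sign $(-1)^{\chi(E,E\otimes L)}=(-1)^{(r-1)K\cdot\beta}$ is compensated by the change of $\epsilon$.

\begin{lem}\label{lem:WCF}
The formula (\ref{WCF}) holds in $\fg$ for the elements $\MM^J_\alpha$.
\end{lem}
\begin{proof}
By induction on the rank, (W1) and convexity, it suffices to compare $J_0$ with an ample $J$ which is close to it in terms of $\alpha$. For the finitely many classes concerned we have $\exp M^{J_0}_{\lambda_0}=\prod^\downarrow_\lambda\exp M^J_\lambda$, with all $\lambda$ close to $\lambda_0$. We must show that
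\begin{align*}
\prod_s^\uparrow\prod_\lambda^\downarrow\exp (M^J_\lambda)^{(s)}=\prod_\lambda^\downarrow\prod_s^\uparrow\exp (M^J_\lambda)^{(s)}.
\end{align*}
It is enough that $(M^J_\lambda)^{(s)}$ commutes with $(M^J_{\lambda'})^{(s-1)}$ for $\lambda>\lambda'$. For semistable $E,F$ of these slopes, $\operatorname{Hom}(E,F\otimes L)=0$ since $L\cdot J\le0$. Also $\Ext^2(E,F\otimes L)=0$, since $(K-L)\cdot J<0$ and $\lambda-\lambda'$ is small. So (\ref{commute}) applies.
\end{proof}

Normalize $J^2=1$. Let $T^J$ be the derivation of $\fg$ given by the derivative of twisting by $e^{\lambda J}$ at $\lambda=0$. Let $T^J_i$ denote its action on the $i$-th argument of a Lie polynomial.

\begin{defi}\label{def:Z}
For $f\in D^\circ$ we put
\begin{align}
\notag Z^J_{r,\beta}(f)&=\sum_\alpha q^{\frac{\Delta(\alpha)}{2r}-\frac{rb}{24}}\,\MM^J_\alpha(f),\\
\label{completion}
\wZ^J_{r,\beta}(f)&=\sum_{n\ge1}\frac1{n!}\sum_{\alpha=\alpha_1+\cdots+\alpha_n}q^{\frac{\Delta(\alpha)}{2r}-\frac{rb}{24}}\,\widehat\WW(\mu^{J_0},\nu^J)(\MM^{J_0}_{\alpha_1},\ldots,\MM^{J_0}_{\alpha_n})(f).
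\end{align}
Here $\alpha$ runs over the classes of rank $r$ with first Chern class $\beta$, we take $J_0=J$, and
\begin{align*}
\nu^J_i=\mu^J(\alpha_i)+\frac{T^J_i}{4\pi yr_i}.
\end{align*}
The function $\widehat\WW$ is expanded in its Taylor series in the $T_i^J$.
\end{defi}

Both series depend only on $\beta$ modulo $r\Lambda$, and the term $n=1$ of (\ref{completion}) is $Z^J_{r,\beta}(f)$. For $S=\PP^2$, $r=2$ and $f=1$ in case (I), the term $n=2$ gives Zagier's completion of the class number series.

An iterated bracket evaluated on $f$ is a finite sum of products $\prod_i\MM_{\alpha_i}(f_i)$, $f_i\in D^\circ$, with coefficients polynomial in $\vec\beta$. The $T_i^J$ differentiate these polynomials. So the Taylor series terminates, and Lemma~\ref{lem:bound} gives the first assertion of the following lemma.

\begin{lem}\label{lem:conv}
Suppose that the series $Z^J_{r'}(f)$ converge on $\hH$ for all $r'<r$, $J$ and $f$. Then $Z^J_r(f)-Z^{J_0}_r(f)$ converges. So does the part $n\ge2$ of (\ref{completion}), with its derivatives in $J$, for any admissible $J_0$. If the series $Z_r^J(f)$ also converge, then (\ref{completion}) is independent of $J_0$.
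\end{lem}
\begin{proof}
The last assertion follows from (W1) and Lemma~\ref{lem:WCF}. Indeed, for a block $I$ the average $\delta_I$ is the Gaussian variable attached to the rank $\sum_{i\in I}r_i$, and $T^J$ acts on a bracket of the letters of $I$ by $\sum_{i\in I}T^J_i$.
\end{proof}

Finally, let $\mathsf I=\sum_nq^{n-b/24}\MM_{(1,0,-n)}$ be the series of Hilbert schemes. Let $\rR$ be the algebra generated by $E_2$ and the series $\mathsf I(g)/\mathsf I(1)$, $g\in D$. We define the \emph{abelianization} of $f\in D$ by
\begin{align*}
\Ab_r(f)(\varphi_1,\ldots,\varphi_r)=\langle\mathsf Ie^{\varphi_1}\cdots\mathsf Ie^{\varphi_r}\rangle(f).
\end{align*}

\subsection{Theta series}
Fix $\gamma$ and write $j=j(\tau)$. On a vector space with a non-degenerate form $(\ ,\ )$, gradient $\nabla$ and Laplacian $\nabla^2$, put
\begin{align*}
(UF)(\varphi)=\Big(\exp\Big(\frac{ic\nabla^2}{4\pi j}\Big)F\Big)\Big(\frac\varphi j\Big),\qquad \Omega_\tau=\exp\Big(\frac{E_2(\tau)\nabla^2}{24}\Big).
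\end{align*}
These operators act on polynomials, and on series of homogeneous functions of decreasing degrees. They are multiplicative in orthogonal sums. We write $U_\tau$ when $\tau$ must be specified. The transformation law of $E_2$ gives
\begin{align}\label{Omega}
(\Omega_{\gamma\tau}UF)(\varphi)=(\Omega_\tau F)(\varphi/j).
\end{align}
In dimension $n$, with $t'=\gamma(\tau+t)-\gamma\tau$, a Gaussian integration gives the identity of power series in $t$
\begin{align}\label{gauss}
U_\tau\big(e^{\pi it(\varphi,\varphi)}F\big)=\Big(\frac{j(\tau)}{j(\tau+t)}\Big)^{n/2}e^{\pi it'(\varphi,\varphi)}\,U_{\tau+t}F.
\end{align}

Take an even lattice of rank $n$ with Weil representation $\rho$, and a polynomial $F$. Consider the vector, indexed by the cosets of the lattice in its dual,
\begin{align*}
\Theta_\tau[F]=\sum_\xi\Big(\kK\Big(\xi-\frac{\nabla}{4\pi y}\Big)F\Big)(\xi)\,q^{(\xi,\xi)/2},
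\end{align*}
where $\nabla$ acts only on $F$. We use two kernels. For a positive definite lattice, $\kK=1$. For a lattice in $\Lambda_{\mathbb Q}$ with $(\xi,\xi)=-\kappa\xi^2$, $\kappa>0$, we take
\begin{align}\label{KM}
\kK(\xi)=-\sqrt{2\kappa y}\,(\dot J\cdot\xi)\,e^{-2\pi\kappa y(J\cdot\xi)^2},\qquad J^2=1,\quad J\cdot\dot J=0.
\end{align}
In both cases
\begin{align}\label{theta}
\Theta_{\gamma\tau}[UF]=j^{n/2}\rho(\gamma)\,\Theta_\tau[F].
\end{align}
To see this, take $F=e^{2\pi i(v,\xi)}$ and expand in $v$. In the first case, (\ref{theta}) is the transformation law of a Jacobi theta series. In the second, it is the derivative in $J$ of the law of Zwegers' theta series~\cite[Chapter~2]{Zw}, with $\bar v$ set to zero in the Taylor expansion.

For $\vec k\in\ZZ^r$ with sum $k$, put $Q(\vec k)=\frac12(\sum k_i^2-k^2/r)$. Let $\theta_k=\sum_{\sum k_i=k}q^{Q(\vec k)}$, $k\in\ZZ/r\ZZ$, be the theta series of $A_{r-1}$. Put $\vartheta(x)=\sum_nq^{n(n-1)/2}x^n$. Then
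\begin{align}\label{decomp}
\vartheta(x)^r=\sum_{k\in\ZZ}\theta_k\,q^{\frac{k(k+r)}{2r}}x^{-k}.
\end{align}
In particular the $\theta_k$ have no common zero. For any sequence $(v_k)$, put
\begin{align*}
\mathcal J[v_k]=\vartheta(x)^{-r}\sum_{k\in\ZZ}v_k\,q^{\frac{k(k+r)}{2r}}x^{-k}.
\end{align*}
Write $x=-e^{2\pi i\zeta}$, and let $\gamma$ act by $(\zeta,\tau)\mapsto(\zeta/j,\gamma\tau)$. For $v$ periodic modulo $r$, and $\rho$ the Weil representation of $A_{r-1}$, the theta decomposition of Jacobi forms reads
\begin{align}\label{Jacobi}
\mathcal J\big[j^{\frac{r-1}2}\rho(\gamma)v\big](\gamma(\zeta,\tau))=\mathcal J[v](\zeta,\tau).
\end{align}

\section{Proof of the main theorems}
We first state two propositions and deduce the theorems from them. The propositions are proved in Subsections~\ref{subsec:blow}--\ref{subsec:mod}.

\subsection{Blow-up formula}
Let $p\colon\wS\to S$ be the blow-up at a point, with exceptional curve $C$. We pull back the mass and an admissible class $J$ which is proportional to an integral class. Restriction to pulled-back formal classes gives a surjection $p_*\colon D(\wS)\to D(S)$.

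\begin{prop}\label{prop:blow}
For each $r\ge1$ there are linear maps $B_k\colon D(\wS)\to D(S)$, $k\in\ZZ$, which preserve $D^\circ$ and whose entries are $q$-series converging on $\hH$, with the following properties.
\begin{itemize}
\item[(i)] $B_kf=\theta_k\eta^{-r}p_*f+(\text{terms of lower weight})$.
\item[(ii)] $Z^{p^*J}_{r,p^*\beta-kC}(f)=Z^J_{r,\beta}(B_kf)$. The same holds for $\wZ$ if the series of rank at most $r$ on $S$ converge.
\item[(iii)] $\Ab_r(B_kf)(\varphi)=\sum_{\sum k_i=k}q^{Q(\vec k)}\Ab_r(f)(p^*\varphi-\vec kC)$.
\item[(iv)] $\bB=\mathcal J[B_k]$ converges for $|q|<|x|<1$ and extends meromorphically to $x\in\CC^*$. The entries of $\eta^r\bB$ are polynomials in $r$.
\end{itemize}
\end{prop}

\subsection{The modular action on descendents}
Let $r=r_1+r_2$ with $r_i>0$, and $f\in D^\circ$. For $E_i$ of rank $r_i$ and center zero, put
\begin{align*}
\delta f=f(E_1e^\psi\oplus E_2)\,N(E_1e^\psi,E_2),\qquad\psi=z+\xi+\omega\in H^0\oplus H^2\oplus H^4.
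\end{align*}
This is a Laurent series in $z^{-1}$ with coefficients in $D^\circ\otimes D^\circ\otimes\CC[\xi,\omega]$. We give $\psi$ the quadratic form $-\kappa\int_S\psi^2$, where $\kappa=r_1r_2/r$. For $\bt=\tau+t$, put
\begin{align*}
\mathsf E(\bt)&=\exp\Big(2\pi i\int_St\cdot\Big(\mathfrak d-\frac r{24}(c_2(S)+u)\Big)\Big)\in D^\circ[[t]],\\
A_r(\bt)&=\upsilon(\gamma)^{rb}\exp\Big(\frac12\int_S(rc_2(S)+r^2u)\log j(\bt)\Big).
\end{align*}

\begin{prop}\label{prop:mod}
The elements of $\rR$ converge on $\hH$, and $\mathsf I(1)=\eta^{-b}$. For each $r\ge1$ there is an automorphism $\uU$ of the vector space $D^\circ$, depending on $\gamma$ and $\tau$, with the following properties. In case (II) it is unchanged under (\ref{dual}).
\begin{itemize}
\item[(i)] $\rR\otimes D^\circ_{\le w}$ has a basis of elements $g_i$ with $\uU g_i(\tau)=A_r(\tau)j^{-w_i}g_i(\gamma\tau)$, for integers $w_i\le w$.
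\item[(ii)] $\uU\,\mathsf E(\bt)=A_r(\bt)\,\mathsf E(\gamma\bt)$.
\item[(iii)] $\delta\circ\uU=(\uU\otimes\uU\otimes U)\circ\delta$.
\item[(iv)] $\bB(\gamma(\zeta,\tau))\circ\uU=\uU\circ\bB(\zeta,\tau)$.
\end{itemize}
\end{prop}

We define the \emph{anomaly}, a vector of functionals on $D^\circ$, by
\begin{align*}
\mathfrak A^J_r=j^{-(r-1)\chi(S)/2}\rho_r(\gamma)^{-1}\,\wZ^J_r(\gamma\tau)\circ\uU-\wZ^J_r(\tau).
\end{align*}

\begin{thm}\label{thm:main}
In cases (I) and (II), for all $r\ge1$, admissible $J$ and $f\in D^\circ$, the series $Z^J_r(f)$ and $\wZ^J_r(f)$ converge on $\hH$, and $\mathfrak A_r^J=0$.
\end{thm}

In case (I) we have $u=1-K$. So Theorem~\ref{thm:A} follows by evaluating on $\mathsf E(\bt)$, and Theorem~\ref{thm:B} by expanding $f$ in the basis $g_i$. In case (II) on $\PP^2$ we have $\ell=-1$ and $b=1$, and Theorem~\ref{thm:C} follows by evaluating on $f=1$.

We prove Theorem~\ref{thm:main} by induction on $r$, for all the surfaces at once. For $r=1$ we have $D^\circ=\CC$, and the theorem is the transformation law of $\eta^{-b}$. In the next two subsections, $r\ge2$ and the theorem is assumed for smaller ranks.

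\subsection{Change of polarization}
\begin{lem}\label{lem:indep}
If all the series $Z^J_r(f)$ converge for one admissible $J$, then they converge for every admissible $J$, and $\mathfrak A_r^J$ is independent of $J$.
\end{lem}
\begin{proof}
Convergence follows from Lemma~\ref{lem:conv}. Let $J$ move with velocity $\dot J$ on the hyperboloid $J^2=1$, keeping $J_0$ fixed in (\ref{completion}).

For complementary sets $I,I'$, the Gaussian variable $\delta_I-\delta_{I'}$ has density $\sqrt{2\kappa y}\,e^{-2\pi\kappa y\lambda^2}d\lambda$, where $\kappa$ is formed from the ranks of $I$ and $I'$. This variable, $(\delta_i-\delta_I)_{i\in I}$ and $(\delta_i-\delta_{I'})_{i\in I'}$ are independent. So by (W2) the derivative of $\widehat\WW$ in the direction $\dot\nu$ is
\begin{align*}
-\frac12\sum_{I}(\dot\nu_I-\dot\nu_{I'})\sqrt{2\kappa y}\,e^{-2\pi\kappa y(\nu_I-\nu_{I'})^2}\,[\widehat\WW_I,\widehat\WW_{I'}].
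\end{align*}
Substitute this in (\ref{completion}). The function $\widehat\WW_I$ involves only differences of the $T_i^J/r_i$, and these do not move the center of the block $I$. The operator part of $\nu^J_I-\nu^J_{I'}$ acts on $\delta f$ as $-J\cdot\nabla_\xi/4\pi y$. Hence the derivative of $\wZ^J_{r,\beta}(f)$ is
\begin{align*}
\frac12\sum_{\substack{r_1+r_2=r\\ \beta_1+\beta_2=\beta}}q^{-\kappa\xi^2/2}\,\big(\wZ^J_{r_1,\beta_1}\otimes\wZ^J_{r_2,\beta_2}\big)\Big(\kK\Big(\xi-\frac\nabla{4\pi y}\Big)\Res_z\delta f\big|_{\omega=0}\Big),
\end{align*}
where $\xi=\beta_1/r_1-\beta_2/r_2$ and $\kK$ is (\ref{KM}).

We check that this expression transforms correctly. The Laplacian in $\psi$ is the Laplacian in $\xi$ plus a multiple of $\partial_z\partial_\omega$, and the latter does not contribute to a residue. Therefore
\begin{align*}
\Res_z(UF)|_{\omega=0}=j\cdot U(\Res_zF|_{\omega=0}).
\end{align*}
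Now apply Proposition~\ref{prop:mod} (iii), the induction hypothesis and (\ref{theta}). The weights add up to
\begin{align*}
\frac{(r_1-1)\chi(S)}2+\frac{(r_2-1)\chi(S)}2+\frac{\chi(S)-2}2+1=\frac{(r-1)\chi(S)}2.
\end{align*}
The lattices $\Lambda(-1)\otimes A_{r_i-1}$ and their orthogonal complement span a finite index sublattice of $\Lambda(-1)\otimes A_{r-1}$. The sum over $\beta_1+\beta_2=\beta$ runs over the cosets of this sublattice in the coset $\beta$, and such sums intertwine the Weil representations. So the derivative of $\mathfrak A^J_r$ vanishes.
\end{proof}

\subsection{The Cremona transformation}
\begin{lem}\label{lem:cremona}
Fix $r\ge2$ and $\tau\in\hH$. Let $X_l,X'_l\in\CC$, $l\in\ZZ/r\ZZ$, satisfy
\begin{align}\label{cremona}
X_l\,\theta_{k_1}\theta_{k_2}\theta_{k_3}-X'_{l+s}\,\theta_{k_1+s}\theta_{k_2+s}\theta_{k_3+s}=0
\end{align}
whenever $l=k_1+k_2+k_3+s$. Then $X=X'=0$.
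\end{lem}
\begin{proof}
The system is symmetric in $X$ and $X'$, so suppose that $X_l\ne0$. Let $\Sigma=\{k:\theta_k\ne0\}$, a non-empty set. If $k_1,k_2,k_3\in\Sigma$, then $k_1+s=l-k_2-k_3\in\Sigma$. Hence $|\Sigma+\Sigma|\le|\Sigma|$, and $\Sigma$ is a coset of a subgroup. If the subgroup were proper, then by (\ref{decomp}) the zero set $-q^\ZZ$ of $\vartheta$ would be invariant under a non-trivial root of unity. This is false, so no $\theta_k$ vanishes.

Take $s=1$ and put $R_k=\theta_k/\theta_{k+1}$. The product $R_{k_1}R_{k_2}R_{k_3}$ is constant on $k_1+k_2+k_3=l-1$, so $R_{k+1}/R_k$ is constant. Hence $\theta_k=\theta_0\,e^{2\pi i(\lambda k^2+\lambda'k)}$, where $\lambda,\lambda'$ are real by periodicity. The right hand side of (\ref{decomp}) is then a single Jacobi theta function, and has simple zeros. This is impossible for an $r$-th power.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
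We begin with $\PP^2$. Let $p,p'\colon Y\to\PP^2$ be the two contractions of the del Pezzo surface of degree six. Let $C_1,C_2,C_3$ be the exceptional curves of $p$, and $H$ the pull-back of a line. The corresponding classes for $p'$ are $H'=2H-\sum C_i$ and $C'_1=H-C_2-C_3$, and so on. Both $H$ and $H'$ are admissible. In case (II) we have $L=-H$ and $K-L=-H'$. So, by (\ref{dual}), Proposition~\ref{prop:blow} applies to $p'$ as well as to $p$.

A class $\beta$ with $\beta\cdot H=l$ and $\beta\cdot C_i=k_i$ has $\beta\cdot H'=l+s$ and $\beta\cdot C_i'=k_i+s$, where $s=l-\sum k_i$. Take $f\in D^\circ(Y)$ of weight $w$, and apply Proposition~\ref{prop:blow} three times on each side. We find that
\begin{align*}
\eta^{3r}\big(Z^H_{r,\beta}(f)-Z^{H'}_{r,\beta}(f)\big)
\end{align*}
is the left hand side of (\ref{cremona}) for $X_l=Z_{r,l}(p_*f)$ and $X'_l=Z_{r,l}(p'_*f)$, plus series on $\PP^2$ with insertions of weight less than $w$ and convergent coefficients.

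The displayed difference converges by Lemma~\ref{lem:conv}. By induction on $w$, the left hand sides of (\ref{cremona}) converge. By Lemma~\ref{lem:cremona}, the matrix of the system is injective at every $\tau$. Cramer's rule shows that $X,X'$ are the expansions of meromorphic functions, and injectivity excludes poles in $\hH$. So all the series of rank $r$ on $\PP^2$ converge. The same then holds on its iterated blow-ups, by Proposition~\ref{prop:blow} and Lemma~\ref{lem:indep}.

For a single blow-up, Proposition~\ref{prop:blow} (ii) says $\mathcal J[\wZ_{r,p^*\beta-kC}]=\wZ_{r,\beta}\circ\bB$. By (\ref{Jacobi}) and Proposition~\ref{prop:mod} (iv), the anomalies satisfy the same relation. Taking Laurent coefficients, we obtain
\begin{align}\label{anomaly}
\mathfrak A^{p^*J}_{r,p^*\beta-kC}=\mathfrak A^J_{r,\beta}\circ B_k.
\end{align}
On $Y$ we have $\mathfrak A^H_r=\mathfrak A_r^{H'}$ by Lemma~\ref{lem:indep}. Suppose that the anomaly of $\PP^2$ vanishes in weights less than $w$. Then $X_l=\mathfrak A_{r,l}(p_*f)$ and $X'_l=\mathfrak A_{r,l}(p'_*f)$ satisfy (\ref{cremona}), so they are zero. Thus the anomaly of $\PP^2$ vanishes. By (\ref{anomaly}) and Lemma~\ref{lem:indep}, so does the anomaly of every iterated blow-up of $\PP^2$.

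Every rational surface has an iterated blow-up which dominates $\PP^2$. So it remains to descend the theorem from $\wS$ to $S$. This follows by induction on the weight from Proposition~\ref{prop:blow} (i), (ii) and (\ref{anomaly}), because the $\theta_k$ have no common zero.
\end{proof}

\begin{rmk}\label{rmk:DT}
In case (I), the formula (\ref{N}) gives
\begin{align*}
[\MM_{\alpha_1},\MM_{\alpha_2}](1)=K\cdot(r_2\beta_1-r_1\beta_2)\,\MM_{\alpha_1}(1)\,\MM_{\alpha_2}(1).
\end{align*}
So the numbers $\MM_\alpha(1)$ obey the same wall-crossing and blow-up formulas as the motivic Euler numbers (cf.~\cite{Toda}, \cite[Section~7]{Moz1}). By induction on the rank and Lemma~\ref{lem:cremona}, the two agree on $\PP^2$. In the notation of~\cite{Toda}, we have $Z_{r,l}(1)=(-1)^{r-1}q^{-r/8}\,\mathrm{DT}(r,l)$ for all $l$.
\end{rmk}

\subsection{Proof of Proposition~\ref{prop:blow}}\label{subsec:blow}
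Put $O_i=\oO_C(-i-1)$ for $i\ge0$, and use the same letter for its point class in $\fg_0$. For a class on $\wS$ we write $k=c_1\cdot C$. Put
\begin{align*}
\Gamma_i=\prod_s^\uparrow\exp O_i^{(s)},\qquad \mathsf O_i=\pi(\log\Gamma_i).
\end{align*}
Let $R$ denote conjugation by $\Gamma_0\Gamma_1\Gamma_2\cdots$ on $\widetilde\fg$, and also the operator $\exp(\ad\mathsf O_0)\exp(\ad\mathsf O_1)\cdots$ on functionals. It is defined on formal sums of fixed positive rank whose discriminants are bounded below. Indeed, there are only finitely many ways to subtract sheaves $O_i$ from a given class while keeping the discriminant above a given bound.

We say that a sum $\widehat v$ on $\wS$ \emph{contracts to} a sum $v$ on $S$ if $R\widehat v$ has no component with $k<0$, and its part with $k=0$ is $p^*v$. Both $R$ and $p^*$ preserve the brackets and the products (\ref{product}), and commute with twists by classes from $S$. Hence contraction is preserved by all these operations.

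\smallskip
\emph{Step 1: rank one.} Let $v^i$ be the sum of the virtual classes of the moduli spaces of $i$-stable sheaves of rank one on $\wS$, in the sense of Nakajima--Yoshioka. We use the following results of~\cite{NY} and~\cite[Theorem~1.1]{KT}, which are collected in~\cite[Section~2]{KLT}.
\begin{itemize}
\item $v^{i+1}=\exp(-\ad O_i)v^i$, and each component of $v^i$ is the class of the Hilbert scheme for $i\gg0$.
\item $\RHom(E,O_i)[1]$ is a vector bundle for $i$-stable $E$, and $\RHom(O_i,E)[1]$ is a vector bundle for $(i+1)$-stable $E$.
\item $v^0$ has no component with $k<0$, and its part with $k=0$ is the pull-back of the classes of the Hilbert schemes of $S$.
\end{itemize}
Conjugate $(v^{i+1})^{(0)}$ by $\Gamma_i$. The factors with $s>0$ act trivially by (\ref{commute}). The factor $s=0$ gives $(v^i)^{(0)}$, and the factors with $s<0$ again act trivially. So the rank one classes $M^{(0)}$ of $\wS$ contract to those of $S$.

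\smallskip
\emph{Step 2: higher rank.} Rescale $J$ to be integral for this step. Let $M_{r,n}$ be the sum of the $M_\alpha^{(0)}$ of rank $r$ and $J$-degree $n$ on $S$, and let $\widehat M_{r,n}$ be the same sum on $\wS$. We claim that $\widehat M_{r,n}$ contracts to $M_{r,n}$.

Extend the action $v\cdot v'$ to $\widetilde\fg$ by using $R\Gamma(E_0)$. Then $O_i^{(s)}\cdot\mathbf 1=0$ for all $s$, since $\chi(O_i)\le0$. For $r\ge2$ and $n>0$, Lemma~\ref{lem:pair} writes $M_{r,n}\cdot\mathbf 1$ as a non-commutative polynomial in the $M_{r',n'}$, $r'<r$, applied to $\mathbf 1$. The polynomial is the same on $S$ and on $\wS$. By induction on $r$,
\begin{align*}
(R\widehat M_{r,n}-p^*M_{r,n})\cdot\mathbf 1
\end{align*}
has no component with $k\le0$.

Let $v$ be a component of $R\widehat M_{r,n}-p^*M_{r,n}$ with $k\le0$. After tensoring with a line bundle from $S$, we may assume that $n>0$ and $\chi(E_0)>0$. Let $a$ be the $H^0$-component of the center of $E_0$. For $f$ invariant under $e^z$ we have
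\begin{align*}
0=(v\cdot\mathbf 1)(a^{\chi(E_0)-1}f)=v(f).
\end{align*}
So $v=0$, which proves the claim.

Applying Definition~\ref{def:M}, we see that the $\MM_\alpha$ of $\wS$ contract to those of $S$. The same follows for the sum of the terms of (\ref{completion}) with fixed ranks and $J$-degrees. The operator $\ad\mathsf O_i$ does not change the $H^0$-component of $\ch_1$, so these statements hold for the normalized functionals on all of $D$. Therefore the same also holds for the products (\ref{product}) of $r$ rank one series, summed over $\vec k$ as in (iii).

\smallskip
\emph{Step 3: the operator $\ad\mathsf O_0$.} The degrees in $z$ of the kernels between the $O_0^{(s)}$ form the Cartan matrix of type $A_\infty$. An iterated bracket with dimension vector $\mathbf d$ has homological degree $2-(\mathbf d,\mathbf d)$. So it vanishes unless $\mathbf d$ is a root, and is then a multiple of a point class. Hence $\mathsf O_0=\sum_{n\ge1}\lambda_n\mathrm{ev}_n$, where $\lambda_n\in\CC$ and $\mathrm{ev}_n$ is evaluation at $O_0(1+e^m+\cdots+e^{(n-1)m})$.

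By (\ref{N}), the transpose of $\ad\mathrm{ev}_n$ preserves $D_{\le w}$. Its entries are polynomials in $r$ and $n$ which vanish at $n=0$. On the graded pieces it is the scalar $-rn\int_{\wS}uC=-mrn$. Put
\begin{align*}
G(x)=\exp\Big(-\sum_n\lambda_nx^n\ad\mathrm{ev}_n\Big).
\end{align*}
To find $\lambda_n$, consider rank one classes with $c_1\in\ZZ C$ and $\chi=1$. Only $\oO_{\wS}$ contributes to $v^0$, while $\oO_{\wS}$ and $\oO_{\wS}(C)$ contribute to $v^1$. Thus $\exp(m\sum n\lambda_nx^n)=1+x$, that is, $\lambda_n=(-1)^{n-1}m/n^2$.

Consequently $G(x)=(1+x)^r\exp\mathsf n(x)$ on the dual of $D_{\le w}$, where $\mathsf n(x)$ is strictly triangular. Its entries are polynomials in $r$. Their coefficients are combinations of $\log(1+x)$ and of rational functions which are regular on $\PP^1\setminus\{-1\}$. Let $G_0(x)$ be obtained from $G(x)$ by replacing $\log(1+x)$ by $0$.

\smallskip
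\emph{Step 4: a triple product.} Let $\widehat v$ be one of the sums of Step 2, of rank $r$ and with $p_*c_1$ fixed, and let it contract to $v$. Form the series
\begin{align*}
V(x)=\sum_\alpha\widehat v_\alpha\,q^{-\chi(\alpha)}x^{-k},
\end{align*}
and weight the components of $v$ by $q^{-\chi(\alpha)}$ as well. By Riemann--Roch, $\Delta/2r+\chi+k(k+r)/2r$ is constant. So each power of $q$ in $V$ has a Laurent polynomial in $x$ as coefficient.

Let $\sigma$ be the twist by $\oO(C)$. It is unipotent, sends $O_i$ to $O_{i+1}$, and satisfies $V(x)=x^r\sigma V(qx)$. Let $V^i(x)$ be the series of $\exp(\ad\mathsf O_i)\exp(\ad\mathsf O_{i+1})\cdots\widehat v$. Then $V^i\to V$ in the $q$-adic topology, and
\begin{align*}
V^1(x)=G(x)V^0(x),\qquad V^{i+1}(x)=x^r\sigma V^i(qx).
\end{align*}
The coefficients of $V^0$ are polynomials in $x^{-1}$, with $V^0(\infty)=p^*v$. By the two equations, those of $V^1$ are Laurent polynomials. As $\log(1+x)$ is transcendental over $\CC(x)$, we get $V^1=G_0V^0$. Put $F(x)=\sigma^{-1}x^{-r}G_0(x)$, which is regular and unipotent at $x=\infty$. Then
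\begin{align*}
V^0(x)=F(x/q)V^0(x/q),\qquad V^{i+1}(x)=G_i(x)V^i(x),
\end{align*}
where $G_i(x)=\sigma^iG_0(q^ix)\sigma^{-i}$. In particular $F(\infty)$ fixes $p^*v$. Iterating, we obtain
\begin{align}\label{triple}
V(x)=\cdots G_1(x)G_0(x)\cdot\lim_{n\to\infty}F(x/q)\cdots F(x/q^n)F(\infty)^{-n}\cdot p^*v.
\end{align}
Powers of a unipotent matrix grow polynomially. So both products converge for $|q|<1$ to meromorphic functions of $x\in\CC^*$, with poles only in $-q^\ZZ$. On the graded pieces their product is
\begin{align*}
\prod_{n\ge0}(1+q^nx)^r(1+q^{n+1}/x)^r=\vartheta(x)^r\prod_{n\ge1}(1-q^n)^{-r}.
\end{align*}
After division by this scalar, the entries are polynomials in $r$.

Define $B_k$ as the transpose of the coefficient of $x^{-k}$ of the operator in (\ref{triple}), multiplied by $q^{-k(k+r)/2r-r/24}$. It commutes with twists from $S$, so it preserves $D^\circ$. Now (i) follows from (\ref{decomp}), and (iv) has just been shown. Statements (ii) and (iii) are (\ref{triple}) for the sums of Step 2. \qed

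\subsection{The local partition function}\label{subsec:local}
The definition of $\Ab_r$ makes sense equivariantly on $\CC^2$, with tangent weights $\varepsilon_1,\varepsilon_2$. Here $\int_S$ is division by $\varepsilon_1\varepsilon_2$, the mass $m$ is a variable, and $u=m(m+\varepsilon_1+\varepsilon_2)$. The rank one series is the sum over partitions
\begin{align}\label{local1}
\sum_\lambda q^{|\lambda|}f(I_\lambda)\prod_{\mathsf w\in T_\lambda}\frac{\mathsf w+m}{\mathsf w},
\end{align}
where $T_\lambda$ is the multiset of tangent weights of the Hilbert scheme at the monomial ideal $I_\lambda$. For $f=1$ it equals $\prod_n(1-q^n)^{-1-u/\varepsilon_1\varepsilon_2}$, by~\cite{CO}. Let $\langle f\rangle$ be (\ref{local1}) divided by this product.

\begin{lem}\label{lem:local}
For $f$ of weight $w$, the series $\langle f\rangle$ is a homogeneous polynomial of degree $w$ in $u,\varepsilon_1^{\pm1},\varepsilon_2^{\pm1}$, where $\deg u=2$. Its coefficients converge on $\hH$.
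\end{lem}
\begin{proof}
The recursion of Ellingsrud--G\"ottsche--Lehn~\cite{EGL} is equivariant. It writes each integral as a universal polynomial in integrals over the surface of polynomials in $m,c_1,c_2$. For $f=\exp(\sum t_k\ch_k)$ the generating series is multiplicative under disjoint unions, so its logarithm is linear in these integrals. Hence $\varepsilon_1\varepsilon_2\log\langle f\rangle$ has coefficients polynomial in $m,\varepsilon_1,\varepsilon_2$. With homogeneity, this puts $\langle f\rangle$ in a finite dimensional space of Laurent polynomials for each monomial $f$. The multiset $T_\lambda$ is invariant under $\mathsf w\mapsto\varepsilon_1+\varepsilon_2-\mathsf w$. So $\langle f\rangle$ is invariant under $m\mapsto-m-\varepsilon_1-\varepsilon_2$, and is a polynomial in $u$.

If $\varepsilon_1/\varepsilon_2\notin\RR$, each $|\mathsf w|$ is bounded below by a constant times the corresponding hook length. Hook lengths in a row or a column are distinct, and a diagram of size $n$ is covered by at most $2\sqrt n$ rows and columns. So the product in (\ref{local1}) is at most $\exp O(\sqrt n\log n)$ in absolute value. Since $f(I_\lambda)$ grows polynomially in $n$, the series converges for $|q|<1$.
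\end{proof}

Let $\Phi(a;\tau)$, $a\in\CC^r$, be the product (\ref{product}) of $r$ copies of $\langle\,\cdot\,\rangle$, evaluated on $1$. It is the Nekrasov partition function with adjoint matter, including its perturbative part. The $\mathsf g_n$ with $n$ even are also invariant under $m\mapsto-m-\varepsilon_1-\varepsilon_2$. So, dropping a constant factor,
\begin{align}\label{shape}
\Phi=\prod_{i<i'}(a_i-a_{i'})^{-u/\varepsilon_1\varepsilon_2}\cdot\exp\sum_{n\ge1}h_n.
\end{align}
Here $h_n$ is a homogeneous rational function of degree $-n$ in the differences $a_i-a_{i'}$, with poles only where they vanish. It is also a homogeneous polynomial of degree $n$ in $u,\varepsilon_1^{\pm1},\varepsilon_2^{\pm1}$. We give $a$ the quadratic form $-\sum a_i^2/\varepsilon_1\varepsilon_2$.

\begin{lem}\label{lem:Nek}
We have $U\Phi(\tau)=j^{\binom r2u/\varepsilon_1\varepsilon_2}\,\Phi(\gamma\tau)$.
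\end{lem}
\begin{proof}
We may assume $r\ge2$. Let the superscripts $[1]$ and $[2]$ denote the substitutions of $(\varepsilon_1,\varepsilon_2-\varepsilon_1)$ and $(\varepsilon_1-\varepsilon_2,\varepsilon_2)$ for $(\varepsilon_1,\varepsilon_2)$. The main theorem of~\cite{KLT} computes the ratio of the series of equivariant $\chi_y$-genera of framed sheaves on the blown-up plane and on the plane. In the cohomological limit the ratio is $\theta_k\prod_n(1-q^n)^{-r}$. By localization, this says
\begin{align}\label{KLT}
\sum_{\sum k_i=k}q^{Q(\vec k)}\,\Phi^{[1]}(a+\varepsilon_1\vec k)\,\Phi^{[2]}(a+\varepsilon_2\vec k)=\theta_k\,\Phi(a).
\end{align}

The change of variables in (\ref{KLT}) is an isometry:
\begin{align*}
-\frac{(a+\varepsilon_1\vec k)^2}{\varepsilon_1(\varepsilon_2-\varepsilon_1)}-\frac{(a+\varepsilon_2\vec k)^2}{(\varepsilon_1-\varepsilon_2)\varepsilon_2}=-\frac{a^2}{\varepsilon_1\varepsilon_2}+\vec k^{\,2}.
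\end{align*}
Also $u/\varepsilon_1\varepsilon_2$ is the sum of its two substitutions. So (\ref{theta}) shows that
\begin{align*}
\Phi'=j^{\binom r2u/\varepsilon_1\varepsilon_2}U^{-1}\Phi(\gamma\tau)
\end{align*}
satisfies (\ref{KLT}) too. It again has the form (\ref{shape}). It remains to prove that, for general $\tau$, there is only one such solution.

Suppose that $\log(\Phi'/\Phi)$ has a non-zero leading term $h$, of degree $-n$ in $a$. Project $\vec k$ to the hyperplane $\sum k_i=0$. By symmetry, for the weights $q^{Q(\vec k)}/\theta_k$ the mean of $\vec k$ is zero and its covariance is a scalar $s_k$. For general $\tau$ we have $s_0\ne s_1$, as one sees at $q=0$. Up to terms of degree $-2$, and terms of degree $-1$ independent of $\vec k$,
\begin{align*}
\frac{\Phi^{[1]}(a+\varepsilon_1\vec k)\,\Phi^{[2]}(a+\varepsilon_2\vec k)}{\Phi(a)}=1-m\sum_{i<i'}\frac{k_i-k_{i'}}{a_i-a_{i'}}.
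\end{align*}
Subtract the equations (\ref{KLT}) for $\Phi$ and $\Phi'$, each divided by its right hand side. In degree $-n$ we get
\begin{align}\label{first}
h^{[1]}+h^{[2]}=h.
\end{align}
In degree $-n-1$ we get the same equation for the next term of $\log(\Phi'/\Phi)$. In degree $-n-2$ we get a term independent of $k$, plus $s_k$ times
\begin{align}\label{second}
\frac12\sum_i\partial_i^2\big(\varepsilon_1^2h^{[1]}+\varepsilon_2^2h^{[2]}\big)-m\sum_{i<i'}\frac{\partial_i-\partial_{i'}}{a_i-a_{i'}}\big(\varepsilon_1h^{[1]}+\varepsilon_2h^{[2]}\big).
\end{align}
As $s_0\ne s_1$, the expression (\ref{second}) vanishes.

Let $g\ne0$ be the coefficient of the lowest power of $m$ in $h$. By (\ref{second}), $\varepsilon_1^2g^{[1]}+\varepsilon_2^2g^{[2]}$ is harmonic in $a$. The Laplacian raises the order of a pole along $a_i=a_{i'}$ by two, so this function has no poles. It has negative degree, so it is zero. Together with (\ref{first}), this says that $g\varepsilon_1\varepsilon_2/(\varepsilon_1+\varepsilon_2)$ is invariant under both substitutions. Being rational, it is independent of $\varepsilon_1,\varepsilon_2$. Thus
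\begin{align*}
g=g_0(a)\,\frac{\varepsilon_1+\varepsilon_2}{\varepsilon_1\varepsilon_2}.
\end{align*}
By homogeneity, $g$ is the coefficient of $m^{n+1}$. But $h$ is a polynomial in $m(m+\varepsilon_1+\varepsilon_2)$, so $g$ is divisible by $(\varepsilon_1+\varepsilon_2)^{n+1}$. Since $n\ge1$, this is a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:mod}}\label{subsec:mod}
We give $\HH^r$ the quadratic form $-\sum_i\int_S\varphi_i^2$.

\smallskip
\emph{Step 1: the partition function of $S$.} Put $\Phi_r(\bt)=\Ab_r(\mathsf E(\bt))$. We claim that
\begin{align}\label{global}
U\Phi_r(\bt)=A_r(\bt)\,\Phi_r(\gamma\bt).
\end{align}
Integrals over Hilbert schemes are deformation invariant, so we may assume that $S$ is toric. Choose equivariant lifts of $L$ and of a basis of $\HH$. Localization and Lemma~\ref{lem:local} show that $\mathsf I(1)=\eta^{-b}$ and that the elements of $\rR$ converge.

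The exponent in (\ref{N}) is an integral over $S$. So the equivariant version of $\Phi_r(\bt)$ is, up to a constant, the product over the fixed points of $S$ of
\begin{align*}
\eta(\tau+t)^{-r(1+u/\varepsilon_1\varepsilon_2)}\;e^{\pi it(\varphi^\circ,\varphi^\circ)}\;\Phi(\varphi;\tau+t).
\end{align*}
In each factor, $t$, $\varphi$ and the mass are restricted to the fixed point, and $\varphi^\circ$ is the projection of $\varphi$ to $\sum\varphi_i=0$. The equivariant Poincar\'e pairing is the sum of the local forms. So $U$ is the product of the local operators, and it specializes to the non-equivariant $U$.

Apply (\ref{gauss}), Lemma~\ref{lem:Nek} and the transformation law of $\eta$. At each fixed point we get a power of $\upsilon(\gamma)$ and the factor
\begin{align*}
\Big(\frac{j(\tau)}{j(\tau+t)}\Big)^{\frac{r-1}2}\,j(\tau+t)^{\frac r2+\frac{r^2u}{2\varepsilon_1\varepsilon_2}}.
\end{align*}
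The first term tends to $1$ in the non-equivariant limit, since the restriction of $t$ tends to $0$. The remaining factors multiply to $A_r(\bt)$, by localization on $S$. This proves (\ref{global}).

\smallskip
\emph{Step 2: a basis of $D$.} Couple a formal class $E$ of rank $r$ to $s$ further ideal sheaves:
\begin{align*}
\Psi_s=\mathsf I^{\otimes s}\Big(\prod_iN(I_ie^{\psi_i},E)\prod_{i<i'}N(I_ie^{\psi_i},I_{i'}e^{\psi_{i'}})\Big).
\end{align*}
Expand for $|z_1|\gg\cdots\gg|z_s|\gg0$, where $z_i$ is the $H^0$-component of $\psi_i$. This is a series in the coordinates of $\psi=(\psi_i)$ with coefficients in $D$. By bimultiplicativity, $\Ab_r(\Psi_s)$ is the expansion of $\Phi_{r+s}(\tau)$.

Grade by the weight plus the degree in $\psi$. By (\ref{N}), the part of $\Psi_s$ of top degree is
\begin{align}\label{top}
\eta^{-sb}\,\Pi(\psi)\prod_{i=1}^s\exp\Big(\sum_{k\ge1}(k-1)!\int_Su\,\psi_i^{-k}\ch_k\Big).
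\end{align}
Here $\Pi(\psi)$ is an invertible series, independent of $\tau$ and homogeneous of degree $-\ell(2rs+s^2-s)$. Let $g$ be the coefficient of a monomial of degree $-w$ in
\begin{align*}
\eta^{sb}\,\Pi(\psi)^{-1}\,\Omega_\tau\Psi_s,
\end{align*}
where $\Omega_\tau$ acts on $\psi$. Then $g\in\rR[r]\otimes D_{\le w}$. We have
\begin{align*}
A_{r+s}(\tau)=A_r(\tau)A_1(\tau)^sj^{\ell(2rs+s^2-s)}.
\end{align*}
So (\ref{global}) for the ranks $r+s$ and $1$, together with (\ref{Omega}), gives
\begin{align}\label{eigen}
U\Ab_r(g)(\tau)=A_r(\tau)\,j^{-w}\Ab_r(g)(\gamma\tau).
\end{align}

The part of $g$ of weight $w$ is the corresponding coefficient of the product of exponentials in (\ref{top}). For $s=1$ these coefficients include all the coordinates of $\ch_k$, modulo products, because $u$ is invertible. For general $s$ they include all products of $s$ such coefficients. So they span $D$. We can therefore choose elements $g_i$ of this kind, of weights $w_i$, whose leading parts form a basis of $D$. Define an automorphism of $D$ by
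\begin{align*}
\uU g_i(\tau)=A_r(\tau)\,j^{-w_i}g_i(\gamma\tau).
\end{align*}
It preserves each $D_{\le w}$, and the entries of $A_r(\tau)^{-1}\uU$ are polynomials in $r$. By (\ref{eigen}),
\begin{align}\label{intertwine}
\Ab_r(\gamma\tau)\circ\uU=U\circ\Ab_r(\tau).
\end{align}
The construction uses only $N$ and $\mathsf I$, so in case (II) it is unchanged under (\ref{dual}).

\smallskip
\emph{Step 3: the identities.} Let $f$ have weight $w$. Up to a non-zero factor, the top term of $\Ab_r(f)$ is the part of $f$ of weight $w$ evaluated at $\ch_k=\sum_i\varphi_i^k/k!$. The coordinates of these power sums for $k\le r$ are algebraically independent, since their Jacobian is a Vandermonde matrix over $\HH$. So $\Ab_r(\tau)$ is injective on $D_{\le w}$ for $r\ge w$.

Fix $w$, and suppose first that all the ranks are large. Then each identity can be checked after applying $\Ab$, using (\ref{intertwine}).
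\begin{itemize}
\item The center of $\bigoplus I_ie^{\varphi_i}$ is the mean of the $\varphi_i$, and $\Ab_r(f)$ is invariant under simultaneous translation of the $\varphi_i$ exactly when $f\in D^\circ$. Hence $\uU$ preserves $D^\circ$, and acts on $D=D^\circ\otimes\CC[\ch_1/r]$ as $\uU\otimes U$.
\item Property (ii) is (\ref{global}).
\item For $f\in D^\circ$, the series $(\Ab_{r_1}\otimes\Ab_{r_2})(\delta f)$ is an expansion of $\Ab_r(f)$, in coordinates which split the quadratic form orthogonally. This gives (iii).
\item Property (iv) follows from Proposition~\ref{prop:blow} (iii), (\ref{theta}) and (\ref{Jacobi}).
\end{itemize}

Now divide out the scalar factors. They are $A_r(\tau)$ in $\uU$, the power $(-z^2)^{-\ell r_1r_2}$ in $\delta$, and $\eta^{-r}$ in $\bB$. They match on the two sides of each identity. Indeed $A_r=A_{r_1}A_{r_2}j^{2\ell r_1r_2}$, and $A_r$ is multiplied by $\eta(\gamma\tau)^r/\eta(\tau)^r$ under a blow-up. What remains are identities between rational functions of the ranks, which are regular at positive integers. They hold for all large ranks, hence for all positive ranks.

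Finally, apply $\Omega_\tau$ to the $g_i$ in the center variable, and then set the center to zero. By (\ref{Omega}), we obtain elements of $\rR\otimes D^\circ$ with the same transformation laws. Their parts of weight $w_i$ span $D^\circ$, so a subset of them gives the bases required in (i). \qed

\end{document}
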